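\documentclass{amsart}
\usepackage{amssymb,enumitem}
\setenumerate[1]{label=(\roman*)}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title[Cancellation and the limits of homological stability]{Scissors automorphism groups: \\ Cancellation and the limits of homological stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kupers, Lemann, Malkiewich, Miller and Sroka identified the homology of scissors automorphism groups in terms of K-theory, for assemblers in which size controls embeddability. We prove their theorem with no volume function, comparison property or minimality: divisibility and cancellation for full objects suffice. We then show that it is false without cancellation, by constructing a free minimal action of a free group on the Cantor set whose topological full group retracts onto the acting group. A restriction of this action is a principal counterexample to Matui's AH conjecture.
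\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A scissors automorphism of an object $P$ cuts it into finitely many pieces and reassembles them into $P$. These maps form a group $\Aut(P)$ in any assembler $\cA$ in the sense of Zakharevich \cite{Zak}. Examples include groups of piecewise isometries of polytopes and topological full groups of ample groupoids.

Kupers, Lemann, Malkiewich, Miller and Sroka \cite{KLMMS} proved that the homology of $\Aut(P)$ is independent of $P$ and agrees with that of $\Omega^\infty_0K(\cA)$. They treat \emph{EAZ-assemblers}, where an object embeds in any object of larger volume, and \emph{S-assemblers}, where an object embeds in any nonempty object. Li \cite{Li} proved the corresponding theorem for minimal ample groupoids with comparison and without isolated units. Recent work has extended its reach by verifying comparison in new cases \cite{ET,GHK,GL,LMW}. In this paper we remove comparison and minimality, and show that what remains of the hypotheses cannot be removed.

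\subsection{Stability from cancellation}
We write $X+Y$ for the formal disjoint union and $kX$ for the union of $k$ copies of $X$. We write $X\cong Y$ for scissors congruence, and $X\le Y$ if there is a scissors embedding of $X$ in $Y$.

\begin{definition}
An object $P$ is \emph{full} if every object embeds in $mP$ for some $m$. We consider two axioms, \emph{divisibility} and \emph{cancellation}.
\begin{description}
\item[(D)] There is a full object $P$ which, for every $k$, is a finite disjoint union of objects $X$ with $kX\le P$.
\item[(C)] If $B$ and $B'$ are full and $B+X\cong B'+X$, then $B\cong B'$.
\end{description}
\end{definition}

Any given object becomes full after passing to the objects that embed in its multiples. A map is \emph{acyclic} if it is a homology isomorphism for every local system on its target. A coefficient module for a group is \emph{abelian} if the commutator subgroup acts trivially.

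\begin{theoremA}\label{thm:A}
For an assembler $\cA$ with a full object, the following are equivalent.
\begin{enumerate}
\item $\cA$ satisfies \textup{(D)} and \textup{(C)}.
\item The map $B\Aut(P)\to\Omega^\infty_{[P]}K(\cA)$ is acyclic for every full $P$, and non-congruent full objects have different classes in $K_0(\cA)$.
\end{enumerate}
In this case every scissors embedding of full objects induces an isomorphism on homology with abelian coefficients, independent of the embedding, and $\Aut(P)$ has perfect commutator subgroup for every full $P$.
\end{theoremA}

This contains both stability theorems of \cite{KLMMS}. In an EAZ-assembler the objects of positive volume are full, (D) follows from the axioms (E) and (A), and (C) follows from (Z). In an S-assembler the nonempty objects are full, (D) is immediate, and (C) is the weak Zylev property proved in \cite[\S3.1]{KLMMS}. Here are two cases which go beyond the earlier results.

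\begin{corollaryA}\label{cor:B}
The conclusions of Theorem~\ref{thm:A} hold in the following cases.
\begin{enumerate}
\item $\cA$ comes from a topologically amenable Hausdorff ample groupoid with compact unit space and no finite orbits, and $P$ is the unit space. For example, one may take any action of a countable amenable group on the Cantor set without finite orbits.
\item $\cA$ is the assembler of polytopes in Euclidean, spherical or hyperbolic $n$-space, $n\geq1$, for any group of isometries with a dense orbit, and $P$ is any nonempty polytope.
\end{enumerate}
\end{corollaryA}

Part (i) uses an inequality from the preprint \cite{LMW}, and follows from \cite{Li,LMW} when the groupoid is minimal. Part (ii) is proved in \cite[\S5]{KLMMS} when the group contains a dense group of translations (in the Euclidean case) or of orientation-preserving isometries (in the other two).

\subsection{Failure of stability}
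The necessity of (C) in Theorem~\ref{thm:A} is only a statement about path components. One might therefore hope that the conclusions about the groups $\Aut(P)$ need nothing beyond (D). In degree one this is the content of Matui's \emph{AH conjecture} \cite[Conjecture 2.9]{Mat16}. It predicts, for every minimal essentially principal \'etale groupoid $G$ with Cantor unit space, an exact sequence
\begin{equation}\label{eq:AH}
H_0(G)\otimes\Z/2\longrightarrow [[G]]^{ab}\overset{I}{\longrightarrow}H_1(G)\longrightarrow0,
\end{equation}
where $[[G]]$ is the topological full group and $I$ is the index map. Our second theorem shows that this hope is false. In its statement the assembler is that of clopen subsets of $X$, so that $\Aut(X)=[[X\rtimes F]]$.

\begin{theoremA}\label{thm:C}
Let $F$ be a free group of rank $r$, where $2\le r\le\aleph_0$. There is a free minimal action of $F$ on the Cantor set $X$, preserving a probability measure, such that:
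\begin{enumerate}
\item The subgroup $F\le\Aut(X)$ is a retract.
\item For $1\le k<r$, the map $H_{k+1}(\Aut(kX);\Q)\to H_{k+1}(\Aut((k+1)X);\Q)$ is not surjective.
\item If $Y\subseteq X$ is nonempty and clopen with $2Y\le X$, then $H_1(\Aut(Y))\to H_1(\Aut(X))$ is not surjective. Neither is the index map of $(X\rtimes F)|_Y$.
\end{enumerate}
\end{theoremA}

This assembler satisfies (D), it has a volume function, and all of its nonempty objects are full. For $r=\aleph_0$, no number of copies of $X$ makes the stabilisation map a homology isomorphism.

\begin{corollaryA}\label{cor:D}
The AH conjecture is false, even for principal groupoids. Moreover, there is a free minimal Cantor action of the free group of rank two whose topological full group has a commutator subgroup that is not perfect, and is strictly larger than the alternating full group.
\end{corollaryA}

The alternating full group is due to Nekrashevych \cite{Nek}. Whether it equals the commutator subgroup for all minimal systems is recorded as open in \cite{DM}. By \cite[Corollary E]{Li} our actions do not have comparison. The first minimal actions without comparison, topologically free actions of the free group of infinite rank, were obtained by Boldrini and Prasad \cite{BP} by a different method.

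\subsection{Overview, sources and open questions}
Sections~\ref{sec:full} and~\ref{sec:stab} prove Theorem~\ref{thm:A}. The strategy is that of \cite{RWW,SW,Li,KLMMS}. The new point is that fullness of complements can replace all estimates of size. Cancellation plays a similar role for $K_1$ of exchange rings \cite{AGOR}. Section~\ref{sec:ex} proves Corollary~\ref{cor:B}.

Section~\ref{sec:counter} proves Theorem~\ref{thm:C} and is independent of the other sections. It uses the games of Marks \cite{Mar}, played with labels in a graph of large girth as in \cite{BCG}. Forcing minimality by inserting patterns is also a known device \cite{GJS,FT}. We use the values of the games to map $B\Aut(kX)$ to the $k$-skeleton of a torus.

We do not know whether the homological conclusions of Theorem~\ref{thm:A} alone imply (C). Our counterexample to \eqref{eq:AH} is a restriction of a transformation groupoid, and we do not show that a transformation groupoid can itself be one. Nothing here bears on the conjectured vanishing of $K_1$ in Euclidean geometry \cite[Conjecture E]{KLMMS}.

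\section{Full objects and cancellation}\label{sec:full}

In this section we draw consequences from (D) and give a criterion for (C). We assume that $\cA$ has a nonempty object, since otherwise there is nothing to prove.

\subsection{Subobjects}
By an object we mean an object of the scissors congruence groupoid, that is, a finite formal disjoint union of objects of $\cA$. We use the following facts from \cite[\S2.4]{KLMMS}.

A \emph{subobject} of $B$ is the image of a scissors embedding. Finitely many subobjects are always unions of pieces of a single cover, so subobjects form a Boolean algebra. An embedding $f\colon X\to B$ identifies the subobjects of $X$ with those of $f(X)$. A family of pairwise disjoint embeddings is the same as an embedding of the disjoint union. Two embeddings $X\to B$ are in the same $\Aut(B)$-orbit if and only if their complements are congruent. The stabiliser of an embedding is the automorphism group of its complement.

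\subsection{Consequences of divisibility}
In this subsection we assume (D).

\begin{lemma}\label{lem:small}
Let $B_1,\dots,B_r$ be full and $k\geq1$. Every object is a finite disjoint union of objects $X$ with $kX\le B_i$ for all $i$.
\end{lemma}

\begin{proof}
The condition passes to subobjects of $X$, so we may treat one $B=B_i$ at a time. Take $P$ as in (D) and $m$ with $P\le mB$. Every object can be cut into pieces that embed in $P$, and hence into pieces $X$ with $kmX\le P\le mB$. Cut $X$ further, so that each of the $km$ copies lands in a single copy of $B$. Some copy of $B$ then receives at least $k$ of them.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $C_1,\dots,C_r$ be full subobjects of $B$, with repetitions allowed. There are a full object $U$ and embeddings $u_i\colon U\to C_i$ that are pairwise disjoint in $B$.
\end{lemma}

\begin{proof}
We first cut a full object $P$ into pieces $Y$, each of which has pairwise disjoint embeddings $f_i\colon Y\to C_i$. By Lemma~\ref{lem:small} we may assume that $rY\le C_i$ for all $i$. Suppose $f_1,\dots,f_{i-1}$ have been chosen, and take disjoint embeddings $g_1,\dots,g_r\colon Y\to C_i$. Cut $Y$ into pieces $Y'$ such that each $f_l(Y')$ with $l<i$ meets at most one $g_j(Y)$. Some $g_j(Y)$ meets none of them, and we take $f_i=g_j$ on $Y'$. Then we continue with each $Y'$ separately.

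Now start with $U$ empty and go through the resulting pieces $Y$ in turn. Let $Y_0\subseteq Y$ be the largest subobject that every $f_i$ sends into the complement of $\bigcup_lu_l(U)$. Replace $U$ by $U+Y_0$ and extend $u_i$ by $f_i$. The embeddings remain disjoint. The rest $Y-Y_0$ is a union of $r$ subobjects which embed in $rU$, so $Y$ embeds in a multiple of the new $U$. At the end $P$ embeds in a multiple of $U$, so $U$ is full.
\end{proof}

\begin{lemma}\label{lem:margin}
Let $C_1,\dots,C_r$ be full subobjects of $B$, where $r\geq1$, and let $X$ be full. There is a subobject $T\subseteq B$ with $T\le X$ such that $B-T$ and all $T\cap C_i$ are full.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:spread} inside $B+X$ to the list consisting of $B$, the $C_i$, and $X$ repeated $r$ times. Let $T$ be the union of the $r$ copies of $U$ chosen in the $C_i$.
\end{proof}

\subsection{A criterion for cancellation}
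Consider the following weak form of comparison.
\begin{description}
\item[(W)] There is an integer $c\geq1$ such that $cX\le2D$ implies $X\le D$ whenever $D$ is full.
\end{description}
Almost unperforation gives (W) with $c=3$. For minimal second countable ample groupoids, almost unperforation is equivalent to comparison \cite{ABBL}. The end of the next proof is Zylev's argument, as in \cite[\S3.1]{KLMMS}.

\begin{proposition}\label{prop:zylev}
\textup{(D)} and \textup{(W)} imply \textup{(C)}.
\end{proposition}

\begin{proof}
We claim that $c^2X\le D+X$ implies $X\le D$ when $D$ is full. Let $l\geq1$ be least with $X\le lD$, and put $m=\lceil(l+1)/4\rceil$. Then $c^2X\le4mD$, and two applications of (W) give $X\le mD$. Hence $l\le m$, which forces $l=1$.

Suppose $B+X\cong B'+X$ with $B,B'$ full. By Lemma~\ref{lem:small}, cancelling one piece of $X$ at a time, we may assume that $c^2X\le B$. View $B$ and $B'$ as subobjects of one object, with complements $X_1\cong X$ and $X_2\cong X$. Lemma~\ref{lem:spread} gives disjoint copies of a full object in $B$ and in $B'$. After moving $B'$ by the involution exchanging these copies, $D=B\cap B'$ is full.

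Since $c^2X\le B\le D+X$, the claim gives $X\le D$. So we can write $D\cong D_0+(X_1\cap X_2)$, and then
\[B=D+(X_2-X_1)\cong D_0+X_2\cong D_0+X_1\cong D+(X_1-X_2)=B'.\qedhere\]
\end{proof}

\section{Stability from cancellation}\label{sec:stab}

In this section we prove Theorem~\ref{thm:A}. In the first two subsections we assume (D) and (C).

\subsection{Connectivity of the complex of embeddings with full complement}
Write $B\succ kX$ if $B\cong kX+A$ for some full $A$.

\begin{lemma}\label{lem:room}
Suppose $B\succ kX$, and $D\subseteq B$ is full with $B-D\le jX$, where $j\le k$. Then $D\succ(k-j)X$.
\end{lemma}

\begin{proof}
Write $B\cong kX+A$ with $A$ full, and $jX\cong(B-D)+Z$. Then $D+(B-D)\cong\big((k-j)X+Z+A\big)+(B-D)$, and (C) applies.
\end{proof}

\begin{definition}
The simplicial complex $E(B,X)$ has as simplices the finite nonempty sets $\sigma$ of pairwise disjoint embeddings $X\to B$ for which the complement $C_\sigma$ of their union is full.
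\end{definition}

\begin{theorem}\label{thm:conn}
If $X$ is full, $d\geq-1$ and $B\succ(2d+3)X$, then $E(B,X)$ is $d$-connected.
\end{theorem}

\begin{proof}
We induct on $d$. For $d=-1$ there is a vertex by hypothesis. Let $d\geq0$, and consider a map from a sphere of dimension at most $d$. Its image lies in a finite subcomplex $K$. Apply Lemma~\ref{lem:margin} to the $C_\sigma$ with $\sigma\in K$, to get $T\subseteq B$. By Lemma~\ref{lem:room} we have $B-T\succ(2d+2)X$, so there is an embedding $v\colon X\to B-T$. It is a vertex, because $T$ is full.

Let $E_v$ be the subcomplex of those $\sigma$ for which $D_\sigma=C_\sigma-v(X)$ is full. It contains $K$, because $D_\sigma\supseteq T\cap C_\sigma$. Call a vertex \emph{good} if it is disjoint from $v$, and \emph{bad} otherwise. The good vertices of $E_v$ span the link $L$ of $v$ in $E(B,X)$, which contracts in $E(B,X)$. So it suffices to show that the pair $(E_v,L)$ is $d$-connected.

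We use the standard link argument \cite[\S2.1]{HV}. Let $\sigma$ be a $p$-simplex of $E_v$ with only bad vertices. The good vertices of its link in $E_v$ span $E(D_\sigma,X)$. Thus $E_v$ is obtained from $L$ by attaching the joins $\sigma*E(D_\sigma,X)$ along $\partial\sigma*E(D_\sigma,X)$, in order of increasing $p$. For $p>d$ this only adds cells of dimension greater than $d$.

For $p\le d$ we have $B-D_\sigma\le(p+2)X$, so $D_\sigma\succ(2d+1-p)X$ by Lemma~\ref{lem:room}. By induction $E(D_\sigma,X)$ is $(d-p-1)$-connected. We are therefore attaching a contractible complex along a $(d-1)$-connected one, as required.
\end{proof}

\subsection{Stability}
The space $\Omega^\infty K(\cA)$ is the group completion of the classifying space of the scissors congruence groupoid, and $K_1(\cA)$ is the filtered colimit of the groups $H_1(\Aut(B))$ \cite[Theorem 4.1, Corollary 4.3]{KLMMS}. In particular there are homomorphisms $\kappa\colon\Aut(B)\to K_1(\cA)$, compatible with all embeddings. Through $\kappa$, a $K_1(\cA)$-module is a coefficient module for all these groups at once.

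\begin{theorem}\label{thm:stab}
An embedding $C\to B$ of full objects induces an isomorphism $H_*(\Aut(C);M)\to H_*(\Aut(B);M)$ for every abelian coefficient module $M$. It does not depend on the embedding.
\end{theorem}

\begin{proof}
First let $M$ be a $K_1(\cA)$-module. We prove the isomorphism in degree $q$ by induction on $q\geq0$, for all embeddings of full objects simultaneously. Put $k=2q+3$.

\emph{Step 1.} Suppose $B=kX+A$, where $A$ is full, $X$ is full and $X=2Y$. Let $C$ be the complement of the first copy of $X$.

The complex $E(B,X)$ is $q$-connected. The link of a $p$-simplex $\sigma$ is $E(C_\sigma,X)$, which is $(q-p-1)$-connected by Lemma~\ref{lem:room} and Theorem~\ref{thm:conn}. That is, $E(B,X)$ is weakly Cohen--Macaulay of dimension $q+1$. By \cite[Proposition 2.14]{RWW}, the semi-simplicial set $W$ of its ordered simplices is then $q$-connected.

For $p\le q+2$, axiom (C) shows that $G_{-1}=\Aut(B)$ is transitive on $W_p$. The simplex given by the first $p+1$ copies of $X$ has stabiliser $G_p=\Aut((k-p-1)X+A)$. The augmented chain complex of $W$ gives a spectral sequence converging to zero in total degrees at most $q$, with
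\[E^1_{p,j}=H_j(G_p;M)\qquad(-1\le p\le q+2).\]
The faces of the chosen simplex differ by permutations of the first $p+1$ copies of $X$. These commute with $G_p$. They also lie in the kernel of $\kappa$, since a transposition of two copies of $2Y$ is a product of two conjugate involutions. So all faces induce the same map. Hence $d^1$ is induced by the inclusion $G_p\to G_{p-1}$ for even $p$, and is zero for odd $p$.

By induction, $E^2_{p,j}=0$ for $j<q$ and $p\le q+1$. No higher differential can therefore affect $E^2_{-1,q}$ or $E^2_{0,q}$, and both vanish. They are the cokernel and kernel of $H_q(\Aut(C);M)\to H_q(\Aut(B);M)$.

\emph{Step 2.} Let $C\subseteq B$ be any full subobject. By Lemma~\ref{lem:spread} there is a full $U$ with $(2k+2)U\le C$. By Lemma~\ref{lem:small} we can cut $B-C$ into pieces $Z$ with $2kZ\le U$. For such a piece, $X=2(Z+U)$ is full and $C\succ kX$. If $C\le C'$, Step 1 therefore applies to both composites of two consecutive maps in
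\[C'\longrightarrow C'+Z\longrightarrow C'+X\longrightarrow C'+X+Z.\]
So all three maps induce isomorphisms in degree $q$. Adding the pieces $Z$ one at a time completes the induction.

\emph{Step 3.} Taking $M=\Z$ and $q=1$ shows that $\kappa\colon H_1(\Aut(B))\to K_1(\cA)$ is an isomorphism for full $B$. So every abelian coefficient module is a $K_1(\cA)$-module.

Finally, take two embeddings $C\to B$ and compose them with $B\to2B$. Their complements are now full, hence congruent by (C), so the embeddings differ by some $h\in\Aut(2B)$. Changing $h$ by an automorphism of the complement, we can arrange that $\kappa(h)=0$. Conjugation by $h$ then induces the identity on $H_*(\Aut(2B);M)$.
\end{proof}

\subsection{Connection to assembler K-theory}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Axiom (C) says exactly that non-congruent full objects have different classes in $K_0(\cA)$.

Assume (i) and let $P$ be full. We argue as in \cite[Corollary 4.5]{KLMMS}. Since every object is a summand of a multiple of $P$, the group completion theorem in the form \cite[Theorem 1.1]{RW} says that the telescope of the spaces $B\Aut(nP)$ maps acyclically to $\Omega^\infty_{[P]}K(\cA)$. Local systems on the target are $K_1(\cA)$-modules, so Theorem~\ref{thm:stab} lets us replace the telescope by its first term. This proves (ii). An acyclic map has perfect kernel on fundamental groups, and here the kernel is the commutator subgroup of $\Aut(P)$.

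Assume (ii), and suppose that a full object $P$ fails the condition in (D) for some $k$. The subobjects $X\subseteq P$ with $kX\le P$ then generate a proper ideal. Choose an ultrafilter $\mathfrak u$ of subobjects of $P$ containing none of them. For an object $B$, let $O(B)$ be the set of ultrafilters of subobjects of $B$ of the form
\[\{D\subseteq B: f^{-1}(D)\in\mathfrak u\},\]
where $Y\in\mathfrak u$ and $f\colon Y\to B$ is an embedding. This is functorial for congruences, and $O(B+B')=O(B)\sqcup O(B')$. Any $k$ distinct elements of $O(P)$ contain pairwise disjoint subobjects, which would give $Y\in\mathfrak u$ with $kY\le P$. So $d=|O(P)|$ satisfies $1\le d<k$.

Take a prime $p>d$, and let $\gamma$ be the mod $p$ reduction of the Chern class $c_{p-1}$ of the permutation representation of $\Aut(pP)$ on $O(pP)$. On the cyclic group permuting the copies of $P$, this representation is $d$ times the regular one. Its total Chern class is $(1-u^{p-1})^d$, with $u$ a generator in degree two, so $\gamma\ne0$. But $\gamma$ vanishes on $\Aut(P)$, which acts through a group of order prime to $p$. Thus $\Aut(P)\to\Aut(pP)$ is not a homology isomorphism, contradicting (ii).
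\end{proof}

\section{Groupoids and classical scissors congruence}\label{sec:ex}

In this section we prove Corollary~\ref{cor:B}. By Proposition~\ref{prop:zylev} it suffices to verify (D) and (W).

\subsection{Ample groupoids}
An ample groupoid $G$ with compact unit space $P$ has an assembler whose objects are the compact open subsets of $P$. A morphism $A\to B$ is a compact open bisection with source $A$ and range in $B$, and a cover is a finite family whose ranges partition $B$. The congruence classes form the type semigroup of $G$, the object $P$ is full, and $\Aut(P)=[[G]]$.

\begin{proof}[Proof of Corollary~\ref{cor:B}(i)]
Every unit is the source of $k$ arrows with distinct ranges, so it has a compact open neighbourhood $X$ with $kX\le P$. Compactness gives (D). By \cite[Theorem B]{LMW}, the type semigroup of a topologically amenable Hausdorff ample groupoid with compact unit space satisfies $3a\le2b\Rightarrow a\le b$. This gives (W).
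\end{proof}

Li \cite{Li} proved that \eqref{eq:AH} is always exact if $[[G]]$ is replaced by $\bigcup_n\Aut(nP)$. So \eqref{eq:AH} itself is exact whenever (D) and (C) hold, whether or not $G$ is minimal.

\subsection{Polytopes}

\begin{proof}[Proof of Corollary~\ref{cor:B}(ii)]
We claim that $5\cdot8^n\vol(P)<\vol(Q)$ implies $P\le Q$. It follows at once that nonempty objects are full and that (D) and (W) hold.

Let $P$ be nonempty, let $\beta(t)$ be the volume of a ball of radius $t$, and take $t$ small. We work separately in each polytope of the formal unions $P$ and $Q$. A maximal $t$-separated subset of $P$ has at most $2\vol(P)/\beta(t/2)$ points. Its Voronoi cells cut $P$ into at most that many polytopes, each inside a closed ball of radius $t$.

Next consider the points of $Q$ at distance at least $2t$ from its complement. A maximal $4t$-separated set of such points has at least $\vol(Q)/(2\beta(4t))$ elements. The open balls of radius $2t$ around them are disjoint and lie in $Q$.

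Since $\beta(4t)/\beta(t/2)\to8^n$, for small $t$ there are more of these balls than pieces of $P$. A group of isometries with one dense orbit has all orbits dense, so each piece can be moved into a ball of its own.
\end{proof}

\section{A free minimal action without stability}\label{sec:counter}

In this section we prove Theorem~\ref{thm:C}. Let $S$ be a basis of $F$. The Cayley tree $T$ has an oriented edge of length one from $g$ to $sg$ for $g\in F$ and $s\in S$, and $F$ acts on it from the right. We let $F$ act on functions $\omega$ on $F$ by $(h\omega)(g)=\omega(gh)$. An \emph{$F$-space} is a nonempty compact metrisable zero-dimensional space with an action of $F$.

\subsection{Flows and game values}
Let $C(Z)$ denote the locally constant real functions on an $F$-space $Z$. A \emph{flow} is a family $\phi=(\phi_s)_{s\in S}$ in $C(Z)$ with all but finitely many members zero. We think of $\phi_s(z)$ as the amount carried from $z$ to $sz$. A flow is a \emph{cycle} if $\sum_s\big(\phi_s(z)-\phi_s(s^{-1}z)\big)=0$ for all $z$.

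\begin{definition}
A \emph{system of values} on $Z$ for $S'\subseteq S$ consists of maps $a_s\colon C(Z)\to\R$, for $s\in S'$, with the following properties.
\begin{description}
\item[(M1)] $a_s$ is monotone, and $a_s(f\circ u)=f(a_s(u))$ for all $u\in C(Z)$ and all nondecreasing $f\colon\R\to\R$.
\item[(M2)] For flows $\phi,\psi$ supported on $S'$,
\[\sum_s\big(a_s(\psi_s)-a_s(\phi_s)\big)\le\max_{z\in Z}\sum_s\big(\psi_s(z)-\phi_s(s^{-1}z)\big).\]
\item[(M3)] $a_s(u+\zeta_s)=a_s(u)+a_s(\zeta_s)$ for all $u\in C(Z)$ and all cycles $\zeta$ supported on $S'$.
\end{description}
\end{definition}

By (M1), the map $a_s$ commutes with rounding and with adding constants. It is $1$-Lipschitz for the supremum norm, and $a_s(u)$ is one of the values of $u$.

\begin{proposition}\label{prop:game}
Let $D\subseteq F\setminus\{1\}$ and $S'\subseteq S$ be finite. There is an $F$-space $\Omega$, with an invariant probability measure and a system of values for $S'$, on which no element of $D$ has a fixed point.
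\end{proposition}

\begin{proof}
Enlarge $S'=\{s_1,\dots,s_n\}$ so that $n\geq1$ and $D\subseteq\langle S'\rangle$. Put $\epsilon=1/(2n)$.

\emph{Step 1: the space.} Choose a prime $p\equiv1\pmod4$ with $2\sqrt p/(p+1)<\epsilon$. By \cite{LPS} there are finite groups $V$, with symmetric generating sets $\Sigma$ of size $p+1$ containing no involutions, whose Cayley graphs have arbitrarily large girth and have all eigenvalues, apart from the simple eigenvalue $p+1$, of absolute value at most $2\sqrt p$. Fix $x,y\in\Sigma$ with $y\ne x^{\pm1}$, and put
\[H_{s_m}=\{(i,\;y^{2m}x^{-1}\sigma xy^{1-2m}i): i\in V,\ \sigma\in\Sigma\}\subseteq V\times V.\]
As a bipartite graph between two copies of $V$, this is isomorphic to the bipartite double cover of the Cayley graph. So it is regular and connected. By the expander mixing lemma,
\begin{equation}\label{eq:mix}
H_s\cap(A\times B)\ne\varnothing\qquad\text{if }s\in S'\text{ and }|A|,|B|\geq\epsilon|V|.
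\end{equation}
For $s\notin S'$ put $H_s=V\times V$. Define
\[\Omega=\{\omega\colon F\to V\mid(\omega(g),\omega(sg))\in H_s\text{ for all }g\in F,\ s\in S\}.\]
Since the $H_s$ are regular, choosing labels uniformly, outwards from the vertex $1$, defines an invariant probability measure.

Let $d\in D$, and follow its reduced expression from $1$ to $d$. This writes $\omega(d)\omega(1)^{-1}$ as a product in which factors $x^{-1}\sigma x$ alternate with nonzero powers of $y$. Each $x^{-1}\sigma x$ reduces to a nonempty word beginning and ending with $x^{\pm1}$. So the product is a nonempty reduced word in $\Sigma$, of length bounded in terms of $D$ and $n$. If the girth is large enough, then $\omega(d)\ne\omega(1)$ and hence $d\omega\ne\omega$.

\emph{Step 2: the values.} Fix $s\in S'$. Removing the edge from $1$ to $s$ cuts $T$ into a left half containing $1$ and a right half containing $s$. Let $L_l$ be the set of vertices of the left half at distance $l$ from $1$, and $R_l$ the set of vertices of the right half at distance $l$ from $s$. For $u\in C(\Omega)$ and $(i,j)\in H_s$, put $\omega(1)=i$ and $\omega(s)=j$, and define
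\[v_s(u;i,j)=\min_{\omega|L_1}\ \max_{\omega|R_1}\ \cdots\ \min_{\omega|L_N}\ \max_{\omega|R_N}\ u(\omega).\]
Each choice ranges over the labellings of a layer that are compatible with the previous layer of the same half. The number $N$ is any integer so large that the layers up to $N$ determine $u$.

Thus the owner of the right half has a strategy guaranteeing $u\geq v_s(u;i,j)$, and the owner of the left half has one guaranteeing $u\le v_s(u;i,j)$. To label its $l$th layer, either strategy needs only its own earlier layers and the layers up to $l$ of the other half.

Put $v_s^+(u;i)=\max_jv_s(u;i,j)$ and $v_s^-(u;j)=\min_iv_s(u;i,j)$, both taken over pairs in $H_s$. List the numbers $v_s^+(u;i)$, for $i\in V$, in nondecreasing order, and let $a_s(u)$ be the one in position $\lceil\epsilon|V|\rceil$. Minima, maxima and order statistics are monotone and commute with nondecreasing functions, so (M1) holds.

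\emph{Step 3: proof of \textup{(M2)}.} Fewer than $\epsilon|V|$ labels $i$ satisfy $v_s^+(u;i)<a_s(u)$. The set $A=\{i:v_s^+(u;i)\le a_s(u)\}$ has at least $\epsilon|V|$ elements, and no edge of $H_s$ joins it to $B=\{j:v_s^-(u;j)>a_s(u)\}$. So $|B|<\epsilon|V|$ by \eqref{eq:mix}. Since $2n\epsilon=1$, there is a label $i$ with
\[v_s^+(\psi_s;i)\geq a_s(\psi_s)\quad\text{and}\quad v_s^-(\phi_s;i)\le a_s(\phi_s)\qquad\text{for all }s\in S'.\]

Put $\omega(1)=i$. For $s\in S'$, give the vertices $s$ and $s^{-1}$ labels attaining this maximum and this minimum respectively. Label the branch of $T$ through $s$ by the right-hand strategy for $\psi_s$ on the edge from $1$ to $s$. Label the branch through $s^{-1}$ by the left-hand strategy for $\phi_s$ on the edge from $s^{-1}$ to $1$. Label any other branches arbitrarily.

These strategies can be run together. Indeed, the $l$th layer of a branch lies at distance $l+1$ from $1$, and its strategy only needs labels at distance at most $l$. We obtain $\omega\in\Omega$ with $\psi_s(\omega)\geq a_s(\psi_s)$ and $\phi_s(s^{-1}\omega)\le a_s(\phi_s)$ for all $s\in S'$. This gives (M2).

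\emph{Step 4: proof of \textup{(M3)}.} We show that each member of a cycle $\zeta$ supported on $S'$ is constant. Suppose each $\zeta_s$ depends only on the layers $L_l,R_l$ of its edge with $l\le N$. In the cycle equation at $\omega$, the only term that depends on the layer $R_N$ of the edge from $1$ to $s$ is $\zeta_s(\omega)$. So $\zeta_s$ is unchanged when we relabel the right half from $R_N$ onwards. The equation at $s\omega$ gives the same for the left half.

If $N\geq1$, this lets us replace $N$ by $N-1$. If $N=0$, it says that $\zeta_s$ is a function on the edges of $H_s$ taking equal values on adjacent edges. Since $H_s$ is connected, $\zeta_s$ is constant.
\end{proof}

\subsection{Passing to a minimal action}
For a finite symmetric set $D\subseteq F\setminus\{1\}$, let $\mathrm{Col}(D)$ be the $F$-space of colourings $c\colon F\to\{0,\dots,|D|\}$ with $c(dg)\ne c(g)$ for all $d\in D$ and $g\in F$. No element of $D$ fixes a point of it.

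\begin{lemma}\label{lem:plant}
Given such a $D$ and a finite $W\subseteq F$, there is a finite $D'\subseteq F\setminus\{1\}$ with the following property. If no element of $D'$ has a fixed point in the $F$-space $Z$, there is a continuous equivariant map $f\colon Z\to\mathrm{Col}(D)$ such that, for all $z\in Z$ and $c\in\mathrm{Col}(D)$, some translate of $f(z)$ agrees with $c$ on $W$.
\end{lemma}

\begin{proof}
Place the finitely many patterns $c|_W$ on right translates of $W$ that are far apart. This gives a finite set $B\subseteq F$ with a colouring $b$ that satisfies the constraints of $\mathrm{Col}(D)$ and contains every pattern. Let $D'$ consist of the nontrivial elements of $D\cup B^{-1}(D\cup\{1\})B$.

Choose a finite clopen partition $Z=\bigsqcup_mZ_m$ with $D'Z_m\cap Z_m=\varnothing$. Start with $M=\varnothing$, and for each $m$ in turn add $Z_m\setminus D'M$ to $M$. The resulting clopen set $M$ is disjoint from $D'M$ and meets every orbit.

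For $z\in M$ and $g\in B$, give $gz$ the colour $b(g)$. If $gz=dg'z'$ with $z,z'\in M$, $g,g'\in B$ and $d\in D\cup\{1\}$, then $g=dg'$ and $z=z'$. So this partial colouring is well defined, and points differing by an element of $D$ get different colours. Now go through the $Z_m$ in turn, giving each uncoloured point $z$ the least colour not yet used on $Dz$. This yields a continuous colouring $\chi$ of $Z$, and we put $f(z)(g)=\chi(gz)$. Then $f(z)|_B=b$ for $z\in M$.
\end{proof}

\begin{proposition}\label{prop:min}
There is a free minimal action of $F$ on the Cantor set $X$ with an invariant probability measure and a system of values for $S$.
\end{proposition}

\begin{proof}
Exhaust $F$ by increasing finite symmetric sets $B_l$. We construct spaces $X_l=\mathrm{Col}(D_l)$ and equivariant maps $X_{l+1}\to X_l$, starting from any $D_0$. Choose a finite $W_l\subseteq F$ such that the restriction of a point of $X_l$ to $W_l$ determines the restriction to $B_l$ of its image in each $X_j$, $j\le l$. Apply Lemma~\ref{lem:plant} to $D_l$ and $W_l$. Let $D_{l+1}$ be a finite symmetric subset of $F\setminus\{1\}$ containing the resulting $D'$ and $B_l\setminus\{1\}$, and take the map $X_{l+1}\to X_l$ supplied by the lemma.

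Let $X$ be the inverse limit. It is an $F$-space, and the action is free because the $D_l$ exhaust $F\setminus\{1\}$. Every nonempty open subset of $X$ contains the preimage of a nonempty $W_l$-cylinder of $X_l$ for some $l$. Every orbit meets this preimage, by the choice of $X_{l+1}\to X_l$. So $X$ is minimal and infinite, and hence a Cantor set.

Exhaust $S$ by increasing finite sets $S_l$. By Proposition~\ref{prop:game} and Lemma~\ref{lem:plant}, there are $F$-spaces $\Omega_l$ with invariant measures, systems of values $a^l$ for $S_l$, and continuous equivariant maps $\Omega_l\to X_l$.

A function $u\in C(X)$ is pulled back from a function in some $C(X_j)$. For $l\geq j$, the latter pulls back to $u_l\in C(\Omega_l)$. Suppose an equation or inequality among finitely many such functions and their translates holds on $X$. The image of $X$ in $X_j$ is the intersection of the images of the $X_l$, so by compactness the same relation holds on $\Omega_l$ for all large $l$.

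Fix a nonprincipal ultrafilter on $\mathbb N$, and define $a_s(u)$ to be the ultralimit of the $a^l_s(u_l)$. These numbers range over a finite set. By the previous paragraph $a_s$ is well defined and inherits (M1), (M2) and (M3). The ultralimit of the integrals of the $u_l$ defines an invariant probability measure.
\end{proof}

\subsection{A map to the skeleton of a torus}
Fix $X$ and $(a_s)$ as in Proposition~\ref{prop:min}. Let $Q=kX=X\times\{1,\dots,k\}$, with projection $\pi\colon Q\to X$, and put $\Gamma=\Aut(Q)$. An element $h\in\Gamma$ is a homeomorphism of $Q$ with $\pi(hq)=c_h(q)\pi(q)$ for a unique locally constant function $c_h\colon Q\to F$.

A \emph{position} is a locally constant map $p\colon Q\to T$. The group $\Gamma$ acts on positions from the right by $(p\cdot h)(q)=p(hq)c_h(q)$. We picture each $q\in Q$ as a token, which starts at $\pi(q)$ and travels through the orbit of this point along the geodesic from $1$ to $p(q)$.

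For $t\in T$, let $\lambda(t;g,s)\in[-1,1]$ be the signed length of the part of the geodesic from $1$ to $t$ that lies in the edge from $g$ to $sg$. The tokens produce the flow
\[\phi(p)_s(z)=\sum_{g\in F}\ \sum_{q\,:\,g\pi(q)=z}\lambda(p(q);g,s),\]
in which only finitely many terms are nonzero. Write $\mathbf 1$ for the position that is constant at the vertex $1$, and put $I(h)=\phi(\mathbf 1\cdot h)$. This is an integer-valued cycle, since $k$ tokens start and $k$ tokens end at each point. Geodesics in a tree add as $1$-chains, so
\begin{equation}\label{eq:equiv}
\phi(p\cdot h)=\phi(p)+I(h).
\end{equation}
By (M3), the formula $\chi(h)=\big(a_s(I(h)_s)\big)_s$ therefore defines a homomorphism $\chi\colon\Gamma\to\Z^{(S)}$ to the free abelian group on $S$. It is compatible with extension by the identity from $kX$ to $(k+1)X$.

\begin{lemma}\label{lem:skeleton}
For every position $p$, at most $k$ of the numbers $a_s(\phi(p)_s)$ are not integers.
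\end{lemma}

\begin{proof}
Write $\phi=\phi(p)$ and fix $z\in X$. Since the action is free, the orbit of $z$ is the vertex set of a copy of $T$. The net outward flows along the edges at $z$ are the numbers $\phi_s(z)$ and $-\phi_s(s^{-1}z)$.

If a token ends in the interior of an edge at $z$, move it to the endpoint of that edge other than $z$. This decreases none of the outward flows and makes all of them integers. Their sum is now the number of tokens starting at $z$ minus the number ending there, which is at most $k$. Hence
\[\sum_s\big(\lceil\phi_s(z)\rceil-\lfloor\phi_s(s^{-1}z)\rfloor\big)\le k\qquad\text{for all }z\in X.\]
By (M2) and (M1), it follows that $\sum_s\big(\lceil a_s(\phi_s)\rceil-\lfloor a_s(\phi_s)\rfloor\big)\le k$.
\end{proof}

Let $\Lambda_k\subseteq\R^{(S)}$ be the $k$-skeleton of the standard cubical structure, consisting of the points with at most $k$ non-integer coordinates. Then $\Lambda_k/\Z^{(S)}$ is the $k$-skeleton of a torus. For $k=1$ it is the wedge of circles $T/F$.

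\begin{proposition}\label{prop:torus}
There is a map $\theta\colon B\Gamma\to\Lambda_k/\Z^{(S)}$ inducing $\chi$ on first homology. For $k=1$, its restriction to $BF$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
Let $E\Gamma$ have simplices the tuples $(h_0,\dots,h_n)$, with the diagonal right action of $\Gamma$. To the point with barycentric coordinates $(t_0,\dots,t_n)$ assign the position $p$ for which $p(q)\in T$ is the unique minimiser of
\[\sum_it_i\,d\big(-,c_{h_i}(q)\big)^2.\]
This assignment is compatible with faces and degeneracies. It is equivariant because $F$ acts on $T$ by isometries.

On a given simplex, the functions $c_{h_i}$ are all constant on the pieces of one finite clopen partition of $Q$. On each piece, $p$ moves continuously in a finite subtree. So $\phi(p)$ is supported on a fixed finite subset of $S$ and varies continuously in the supremum norm. By Lemma~\ref{lem:skeleton}, the formula $\big(a_s(\phi(p)_s)\big)_s$ gives a continuous map $E\Gamma\to\Lambda_k$. It is equivariant with respect to $\chi$, by \eqref{eq:equiv} and (M3). We let $\theta$ be the map on quotients.

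Now let $k=1$. On $EF\subseteq E\Gamma$ the positions are constant, which gives an $F$-equivariant map $EF\to T$. For the position that is constant at $t$, the function $\phi(p)_s$ is the constant $\sum_g\lambda(t;g,s)$, and $a_s$ returns this constant. The resulting map $T\to\Lambda_1$ covers the standard identification $T/F=\Lambda_1/\Z^{(S)}$. So $\theta|_{BF}$ is the homotopy equivalence $BF\to T/F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(i) For $k=1$, Proposition~\ref{prop:torus} gives a retraction $\rho\colon\Aut(X)\to F$ on fundamental groups. Its composite with the abelianisation $F\to\Z^{(S)}$ is $\chi$.

(ii) Take distinct $s_0,\dots,s_k\in S$, and consider the cup product $\chi_{s_0}\cdots\chi_{s_k}$ of the corresponding coordinates of $\chi$, with rational coefficients. It vanishes on $\Aut(kX)$, where it is pulled back from a $k$-dimensional complex. It does not vanish on $\Aut((k+1)X)$. Indeed, letting $s_i$ act on the $i$th copy of $X$ gives a subgroup $\Z^{k+1}$ on which the $\chi_{s_i}$ are the coordinate functions. So restriction is not injective on $H^{k+1}(-;\Q)$, and (ii) follows by duality.

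(iii) Since $2Y\le X$, the object $Y$ is congruent to each of two disjoint clopen subsets $Y_1,Y_2\subseteq X$. The elements of $\Aut(X)$ exchanging disjoint congruent subsets are involutions, so they lie in the kernel of $\rho$. We need to compare $\rho$ on $\Aut(Y)$ and on the $\Aut(Y_i)$. Cut $Y$ into the subset $A$ carried into $Y$ by a given congruence $e_1\colon Y\to Y_1$ and its complement; rather than follow these pieces, we use the following uniform description.

Let $e_i\colon Y\to Y_i$ be the congruences, and let $\tau$ be the involution exchanging $Y_1$ and $Y_2$ by $e_2e_1^{-1}$. The subgroups $\Aut(Y_1)$ and $\Aut(Y_2)=\tau\Aut(Y_1)\tau$ commute and have the same image under $\rho$. This image is an abelian subgroup of $F$, hence cyclic. Therefore $\chi(\Aut(Y_1))$ is cyclic. For $h\in\Aut(Y)$, the tokens of $e_1he_1^{-1}$ travel first along $e_1^{-1}$, then along $h$, then along $e_1$. The first and last contributions to the flow cancel, so $I(e_1he_1^{-1})=I(h)$. Thus $\chi(\Aut(Y))=\chi(\Aut(Y_1))$ is cyclic. As $\chi(\Aut(X))=\Z^{(S)}$ has rank at least two, $H_1(\Aut(Y))\to H_1(\Aut(X))$ is not surjective.

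Put $G=X\rtimes F$. Computing $H_1(G)=H_1(F;C(X,\Z))$ with the Cayley tree identifies it with the group of integer-valued cycles, and identifies the index map with our $I$. By minimality $Y$ meets every orbit, so the inclusion induces an isomorphism $H_1(G|_Y)\cong H_1(G)$ \cite[\S3]{Mat12}, compatible with the index maps. The constant cycles show that $(a_s)$ maps $H_1(G)$ onto $\Z^{(S)}$. The image of $I(\Aut(Y))$ under this map is $\chi(\Aut(Y))$, which is cyclic. So the index map of $G|_Y$ is not surjective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Take $F$ of rank two. By freeness there is a nonempty clopen $Y\subseteq X$ disjoint from one of its translates, so that $2Y\le X$. The groupoid $(X\rtimes F)|_Y$ is Hausdorff, second countable, principal and minimal, with Cantor unit space. By Theorem~\ref{thm:C}(iii), the sequence \eqref{eq:AH} is not exact at $H_1$ for this groupoid.

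The retraction $\rho$ maps the commutator subgroup of $\Aut(X)$ onto $[F,F]$, which is a nontrivial free group. So this subgroup is not perfect. The alternating full group is generated by elements of order three, and therefore lies in the kernel of $\rho$.
\end{proof}

\end{document}
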